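\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}\newcommand{\bU}{\mathbf U}\newcommand{\bZ}{\mathbf Z}
\newcommand{\sn}{\mathsf n}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\disc}{disc}
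\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[Counting mod $\ell$ Galois representations]{Polynomial bounds for the number of mod $\ell$ Galois representations and of number fields with Galois group of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a number field has only polynomially many semisimple mod $\ell$ Galois representations of given dimension and bounded conductor, provided $\ell$ is large in terms of the dimension and the degree. No parity or self-duality is assumed. For such $\ell$ this proves the finiteness conjecture of Khare and Moon. It also gives Malle's upper bound, up to a constant factor in the exponent, for the simple groups of Lie type of bounded rank and characteristic $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

We bound the number of semisimple mod $\ell$ Galois representations with bounded conductor, uniformly in the field of coefficients. Let $k$ be a number field with absolute Galois group $G_k$ and absolute discriminant $D_k$. For a continuous representation $\bar\rho:G_k\to\GL_d(\overline\F_\ell)$, let $N(\bar\rho)$ be the norm of its prime-to-$\ell$ Artin conductor.

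\begin{theorem}\label{thm:main}
There is a constant $C_0$, depending only on $d$ and $[k:\Q]$, such that for every prime $\ell>C_0$ and every $X\ge1$,
\[
\#\{\bar\rho:G_k\to\GL_d(\overline\F_\ell)\text{ semisimple, up to isomorphism}:N(\bar\rho)\le X\}\le(\ell D_kX)^{C_0}.
\]
\end{theorem}

That this set is finite was conjectured by Khare \cite{Kh} and Moon \cite{Mo}. Finiteness was known for solvable images \cite{MT}, and for odd two dimensional representations of $G_\Q$ by the theorem of Khare--Wintenberger \cite{KW}. See \cite{LX} for the history, and for the failure of the analogue over function fields of characteristic $\ell$.

For a transitive group $G\le S_n$, let $\mathcal F_{\disc,k}(G;X)$ be the set of surjections $G_k\to G$ whose associated degree $n$ extension has discriminant of norm at most $X$. Put $a(G)=\min_{g\ne1}(n-\#\{\text{orbits of }g\})$. Malle \cite{Ma} predicts that $\#\mathcal F_{\disc,k}(G;X)\ll X^{1/a(G)+\epsilon}$.

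\begin{corollary}\label{cor:malle}
Suppose that $G$ has a faithful semisimple representation of dimension $d$ over $\overline\F_\ell$, where $\ell>C_0$.
\begin{enumerate}[(i)]
\item There are $\ll_{k,G}(N\mathfrak n)^{dC_0}$ surjections $G_k\to G$ unramified at the primes not dividing a given ideal $\mathfrak n$.
\item $\#\mathcal F_{\disc,k}(G;X)\ll_{k,G}X^{dC_0/a(G)}$.
\end{enumerate}
In particular, there is a constant $C=C(r,[k:\Q])$ such that $\#\mathcal F_{\disc,k}(G;X)\ll_{k,G}X^{C/a(G)}$ for every simple group $G$ of Lie type of rank at most $r$ and characteristic greater than $C$, in every faithful transitive action.
\end{corollary}

The closest earlier result, and the starting point of this paper, is due to Alberts \cite{Al}. He used Serre's conjecture to prove the bound $X^{5/a(G)+\epsilon}$ for irreducible $G\le\PGL_2(\F_q)$ and $k=\Q$, counting only odd representations. In large characteristic, Corollary \ref{cor:malle} removes the restrictions on rank, base field and parity. For groups of Lie type of rank $r$ in primitive actions, Lemke Oliver \cite{LO1} obtains exponents $O_r(1)$. For regular actions he obtains $O(|G|^{-1/2})$ \cite{LO2}, where we obtain $O(|G|^{-1})$.

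To prove Theorem \ref{thm:main}, we record the Lie type part of the image of $\bar\rho$ by an irreducible orthogonal representation of bounded dimension. Such a representation is odd in the sense required for potential automorphy \cite{BLGGT}, however complex conjugation acts. Potential automorphy is not enough for counting, because the auxiliary field depends on $\bar\rho$. We therefore need the following descent theorem. We know of no published proof, and most of the paper is spent proving it.

\begin{theorem}\label{thm:descent}
Let $r:G_\Q\to\GL_D(\overline\Q_\ell)$ be continuous and self-dual up to twist. Suppose that over some totally real Galois number field, $r$ is irreducible and attached to a regular algebraic, essentially self-dual, cuspidal automorphic representation. Then $r$ is attached to such a representation over $\Q$.
\end{theorem}

The proof has two parts. We first establish arbitrary base change for a class of forms on unitary groups, by showing that a Hecke algebra is connected. This route to functoriality was proposed by Dieulefait--Pacetti \cite{DP}. Our argument uses Eichler's decomposition of a definite lattice, much as Mazur \cite{Mz} uses the indecomposability of a Jacobian, together with the good dihedral primes of \cite{KW}. We then prove a converse theorem that needs twists only by these forms. It uses the Whittaker series of Cogdell--Piatetski-Shapiro \cite{CPS} and, like Venkatesh's converse theorem (see \cite{BFL}), a Poincar\'e series.

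\begin{remark}
We do not treat small $\ell$, and we have not computed $C_0$. For $k=\Q$ and $G=\PSL_2(\F_q)$ or $\PGL_2(\F_q)$, Proposition \ref{prop:orth} applied to the adjoint representation gives $X^{C/a(G)}$ with $C$ absolute, in all signatures, as soon as the characteristic is at least $11$.
\end{remark}

\section{Proof of the results}

Throughout, $E$ is an imaginary CM field with maximal totally real subfield $F$, and $\epsilon$ is the cyclotomic character. RACSDC means regular algebraic, conjugate self-dual and cuspidal. The terms \emph{polarized}, \emph{connected} and \emph{potentially diagonalizable} are as in \cite{BLGGT}, and \emph{adequate} is as in \cite{T17}. Two local representations are \emph{potentially connected} if they are connected over a finite extension.

\subsection{Automorphy lifting}

Let $m\ge5$ be a prime and $\pi$ a RACSDC representation of $\GL_m(\A_E)$, with $p$-adic representation $r_\pi$. It has \emph{weight zero} if the Hodge--Tate weights are $0,\dots,m-1$. We use the following results.

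\begin{enumerate}[(L1)]
\item $\pi$ is tempered, and $r_\pi$ satisfies local-global compatibility everywhere \cite{Ca}. In any dimension, automorphy of a polarized representation is unaffected by solvable Galois extensions of CM or totally real fields over which it stays irreducible \cite[Lemma 2.2.2]{BLGGT}.

\item Suppose the only roots of unity in $E$ are $\pm1$. Let $r$ be a finitely ramified lift of $\bar r_\pi$, de Rham with distinct Hodge--Tate weights, with $r^c\cong r^\vee\epsilon^{1-m}$ and $\bar r(G_{E(\zeta_p)})$ adequate. Then $r$ is automorphic in each of these cases.
\begin{enumerate}[(a)]
\item $p>2(m+1)$, and $r,r_\pi$ are potentially diagonalizable above $p$ \cite[Theorem 4.2.1]{BLGGT}.
\item $p>2(m+1)$, and $r,r_\pi$ are potentially connected at every finite place (\cite[Theorem 2.3.1]{BLGGT} with (L1)).
\item $\pi$ and $r$ are ordinary, and the image of $\bar r$ contains a regular semisimple element (\cite[Theorem 9.1]{T12} and \cite[Corollary 7.3]{T17} for odd $p$; \cite[Theorem 5.7.14]{BCGP} for $p=2$, where we use that $m$ is odd).
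\end{enumerate}
For $p>2(m+1)$, irreducible groups are adequate \cite[Appendix]{T12}.

\item Let $p>2(m+1)$ and $\zeta_p\notin E$. Suppose $r_\pi$ is potentially diagonalizable above $p$ and $\bar r_\pi|_{G_{E(\zeta_p)}}$ is irreducible. Let $S$ be a finite set of places of $F$, split in $E$, containing those above $p$ and those where $\bar r_\pi$ ramifies. Choose a lift of $\bar r_\pi$ at one place above each place of $S$, regular and potentially diagonalizable above $p$. Then $\bar r_\pi$ arises from a RACSDC $\pi'$, unramified outside $S$, with $r_{\pi'}$ connected to the chosen lifts \cite[Theorem 4.4.1]{BLGGT}. For the lifts used below, this forces the same inertial type and monodromy \cite[\S\S1.3--1.4]{BLGGT}.

\item Over an unramified extension of $\Q_p$, a crystalline representation with distinct weights in an interval of length at most $p-2$ is potentially diagonalizable. Two such with the same weights and reduction are connected \cite[\S1.4]{BLGGT}. If the weights are $0,\dots,m-1$, the inertial characters of the reduction have base $p$ digits in $[0,m-1]$, up to a common sign. So for $p>2m^2$ with $m\mid p-1$, no two of them differ by $\bar\epsilon^{(p-1)/m}$.
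\end{enumerate}

\subsection{Tame inertial types}

Let $\omega,\omega_m$ be the Teichm\"uller lifts of the fundamental characters of $I_{\Q_p}$ of levels $1$ and $m$. For digits $0\le d_i<p$, we have the \emph{principal series type} $\bigoplus_{i<m}\omega^{d_i}$ and the \emph{cuspidal type} $\bigoplus_{i<m}\chi^{p^i}$ with $\chi=\omega_m^{\sum d_ip^i}$. Call a type \emph{good} if any two potentially crystalline representations of $G_{\Q_p}$ of that type, with weights $0,\dots,m-1$ and isomorphic reductions, are potentially connected.

\begin{lemma}\label{lem:types}
\begin{enumerate}[(i)]
\item Let $t$ be prime. Every large prime $p\equiv1\pmod t$ has a good principal series type with distinct characters and no nontrivial self-twist, whose image contains $\operatorname{diag}(\zeta_t,1,\dots,1)$.
\item Let $t\equiv1\pmod m$ be a large prime. Every sufficiently large prime $p$ of order $m$ modulo $t$ has a good cuspidal type with $\chi$ of order $t$.
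\item In {\rm(ii)}, any reduction of a $t$-adic unramified twist of the Steinberg representation of $G_{\Q_p}$ has a lift of that cuspidal type.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorem 7.3.2]{LLLM}, for each $e$ there is a nonzero integral polynomial $P_e$, independent of $p$, with the following property. If $p\nmid P_e(d)$, then over a coefficient ring of ramification index $e$, the lifting ring of any semisimple residual representation, with our type and weights, is a domain or zero. It is moreover smoothly equivalent to a completed local ring of a local model. These models lie in one family of finite type over $\Z$, so their special fibres have multiplicities at most some $c=c(m)$. Hence the lifting ring has at most $c$ geometric components. For $p>c$ they are all defined over an extension of ramification index $c!$. So there is only one if $p\nmid P(d)$, where $P=P_1P_{c!}$. We may take $P$ symmetric and divisible by every $d_i-d_j$.

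Every representation has a lattice over $\overline\Z_p$ with semisimple reduction, and any two of its lattices are potentially connected \cite[proof of Lemma 1.4.1]{BLGGT}. Thus the type is good if $p>c$ and $p\nmid P(d)$. For (i), fix positive integers $d\equiv(1,0,\dots,0)\pmod t$ with $P(d)\ne0$.

For (ii), fix the class $\zeta$ of $p$ modulo $t$, and let $a_i\in(0,t)$ represent $a\zeta^i$. The digits of $a(p^m-1)/t$ are the numbers $(pa_i-a_{i+1})/t\equiv-a_{i+1}/t\pmod p$. The points $(a_i/t)_i$, as $a$ varies, equidistribute in $\{x\in(\R/\Z)^m:\sum x_i=0\}$ when $t\to\infty$. Indeed, a fixed nonconstant relation $\sum k_i\zeta^i\equiv0$ holds for only finitely many $t$. So for large $t$ there are $a$ and an integer $b$ with $P((b-a_i/t)_i)\ne0$. For large $p$ the twist of our type by $\omega^b$ is then good, and goodness is invariant under twisting.

For (iii), up to unramified twist the reduction is a representation of $\langle\sigma\rangle\rtimes\langle\phi\rangle=C_t\rtimes C_m$ that is regular on $C_m$. The ring $\Z_t[C_t]$ is generated by $y=\sum_{a\in\F_t^\times}[a]^{-1}\sigma^a$, and $\phi y\phi^{-1}=[p]y$, where brackets denote Teichm\"uller lifts. In an eigenbasis of $\phi$ we have $ye_i=\bar c_ie_{i+1}$ for $i\in\Z/m$, with $\prod\bar c_i=0$. Choose lifts $c_i\in\overline\Z_t$ with $\prod c_i=\chi(y)^m$. The lifted $y$ has the distinct eigenvalues $\chi^{p^i}(y)$, and defines the required lift.
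\end{proof}

\subsection{Base change}

Assume that $F\ne\Q$ and that $E/F$ is unramified at all finite places. Let $\widetilde E\supseteq E$ be a CM field, Galois over $\Q$, such that
\begin{equation}\tag{$*$}
[\widetilde E(\zeta_j):\widetilde E]\nmid m\quad\text{for $j=4$ and for every odd prime $j$.}
\end{equation}
There is a finite set $\mathcal K$ of primes greater than $2m^2$, split in $\widetilde E$, such that $(*)$ holds for every field in which they split. Indeed, one split prime $p$ handles every $j\nmid p^m-1$, and Chebotarev's theorem gives a prime for each remaining $j$.

Take primes $t_0\equiv1\pmod m$ and $t_1$, large in terms of $m$. Add to $\mathcal K$ two primes $p_0,p_1$, split in $\widetilde E$, with a cuspidal type $\theta_0$ and a principal series type $\theta_1$ given by Lemma \ref{lem:types} for $t_0$ and $t_1$. The set $\mathcal K$ can be chosen to avoid any given finite set. Fix places $v_i\mid p_i$ of $E$. Call a RACSDC representation of $\GL_m(\A_E)$ \emph{marked} if it has type $\theta_i$ at $v_i$ and is unramified at all places above $\mathcal K$ other than the $v_i,v_i^c$.

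\begin{proposition}\label{prop:bc}
If $\tau$ is marked and $E\subseteq E'\subseteq\widetilde E$, then $r_\tau|_{G_{E'}}$ is attached to a RACSDC representation.
\end{proposition}

\begin{proof}
Fix $E'$, and say that $\pi$ \emph{transfers} if $r_\pi|_{G_{E'}}$ is automorphic. The type $\theta_0$ makes $r_\pi|_{G_{E'}}$ irreducible, and also $\bar r_\pi|_{G_{E'}}$ if $p\ne p_0,t_0$. So by (L1) we may replace all our fields by their composita with a totally real solvable Galois extension of $\Q$ in which $\mathcal K$ splits. We then impose $\theta_i$ at every place above $v_i$.

As $m$ is prime, an irreducible $\bar r_\pi|_{G_{E'}}$ stays irreducible over $E'(\zeta_p)$ unless it is induced from a subextension of degree $m$. This cannot happen if $m\nmid p-1$. By (L4), it also cannot happen if $p>2m^2$ is unramified in $\widetilde E$, and $\pi$ has weight zero and is unramified at some place above $p$. We use these two facts without comment.

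There is a marked $\tau'$ that transfers. To see this, take a cyclic extension of $\Q$ of degree $m$ in which $p_0$ is inert and the rest of $\mathcal K$ splits. Induce from its compositum with $E$ a conjugate self-dual Hecke character with regular infinity type and suitable ramification above $\mathcal K$ \cite{AC}. We will link $\tau$ to $\tau'$ by congruences.

\step{Step 1: weight zero.} Take a large prime $t\not\equiv1\pmod m$ split in $\widetilde E$, and consider the $t$-adic representations. Look at the places above $t$ and above the primes outside $\mathcal K$ where $\tau$ or $\tau'$ ramifies. After a solvable extension \cite[Lemma 4.1.2]{CHT}, they split in $E/F$, and $\bar r_\tau,\bar r_{\tau'},\bar\epsilon$ are trivial there. Apply (L3) with the lift $\bigoplus_{i<m}\epsilon^{-i}$ above $t$. By (L2a), we may now assume that $\tau,\tau'$ have weight zero and ramify only at the marked places.

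\step{Step 2: Steinberg places.} Let $\Sigma_0$ consist of the primes that are at most $2m^2$ or ramify in $\widetilde E$. Take a new large prime $t$ as in Step 1. Let $L/\Q$ be a finite Galois extension containing $\widetilde E(\zeta_t)$ over which $\bar r_\tau,\bar r_{\tau'}$ are trivial.

By Kummer theory, adjoining to $L(\mu_\infty)$ all roots of the primes in $\Sigma_0\cup\mathcal K$ gives a Galois group that is open in a power of $\widehat\Z$. So there are a prime $p_*$ split in $L$ and a real subfield $A\subset\Q(\zeta_{p_*})$ in which $\mathcal K$ splits, while each prime of $\Sigma_0$ has residue degree divisible by $[L:\Q]$. Pass to the composita with $A$, and put $\Sigma=\Sigma_0\cup\{p_*\}$. Now $\widetilde E$ is unramified outside $\Sigma$. The places above $\Sigma$ split in $E/F$, and $\bar r_\tau,\bar r_{\tau'},\bar\epsilon$ are trivial there.

Let $L'/\Q$ be a finite Galois extension containing $L\widetilde E$ and every degree $m$ extension of $E'$ unramified outside $\Sigma\cup\{p_0,p_1\}$. Choose a large prime $t_2\equiv1\pmod m$ split in $L'$. Then choose a large prime $p_2$, split in $L'$ and of order $m$ modulo $t_2$, and a place $v_2\mid p_2$ of $E$. Let $\theta_2$ be the type given by Lemma \ref{lem:types}(ii).

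Using (L3) and (L2a) modulo $t$, we may make $\tau,\tau'$ unramified twists of Steinberg at $v_2$ and at all places above $\Sigma$. Using them again modulo $t_2$, with Lemma \ref{lem:types}(iii), we may change the component at $v_2$ to type $\theta_2$. Thus $\tau,\tau'$ lie in the set $\mathcal A$ of weight zero representations that are unramified twists of Steinberg above $\Sigma$, have the types $\theta_0,\theta_1,\theta_2$ at the chosen places, and are unramified away from these places and their conjugates.

\step{Step 3: if $\pi,\pi'\in\mathcal A$ are congruent modulo any prime $p$ and $\pi$ transfers, then so does $\pi'$.} Let $\bar r$ be their common reduction over $E'$. It is irreducible because of $\theta_0$ or $\theta_2$.

Suppose $p\notin\Sigma$. Since $F\neq\Q$, there is a place above $p$ where $\pi$ is unramified, so $\bar r$ is irreducible over $E'(\zeta_p)$. Above $p$, the two representations are potentially connected by (L4) or by goodness. At any other place they are both potentially unramified or both twists of Steinberg, so again they are potentially connected \cite[\S3]{Ta}. Hence (L2b) applies.

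Suppose $p\in\Sigma$. Both representations are ordinary, being Steinberg of weight zero above $p$ \cite[\S5]{Ge}. We claim that $\bar r$ is primitive. Otherwise it is induced from an extension of degree $m$. That extension is unramified above $p_2$, where inertia acts through a group of prime order $t_2>m$. So it lies in $L'$, and $v_2$ splits in it. This contradicts the irreducibility of $\bar r$ at $v_2$.

Thus $\bar r$ is irreducible over $E'(\zeta_p)$, which gives adequacy if $p>2(m+1)$. For smaller $p$, the image is primitive and contains a homology of order $t_1$. By Wagner's theorem \cite{Wg} it has $\SL_m(q)$ or $\SU_m(q)$ as a normal subgroup of index prime to $p$. Here $q$ is a power of $p$, which is large because $t_1$ is. These groups are perfect, their semisimple elements span the matrix algebra, and their $H^1$ with coefficients in the dual Weyl module $\mathfrak{gl}_m/\text{scalars}$ vanishes for large $q$ \cite{CPSK,Av}. So we have adequacy again. The type $\theta_2$ supplies a regular semisimple element, and (L2c) applies.

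\step{Step 4: connectedness.} Let $\bU/F$ be the unitary group of a division algebra of degree $m$ over $E$ that is compact at infinity, is the unit group of a local division algebra above $\Sigma$, and is quasi-split elsewhere. It exists because $m$ is odd. By base change and the Jacquet--Langlands correspondence (\cite[\S3.3]{CHT}, \cite[\S4]{T15}), the members of $\mathcal A$ correspond exactly to the automorphic representations of $\bU$ with the following components. They are trivial at infinity and unramified characters above $\Sigma$, contain the representation of $\GL_m(\F_{p_i})$ attached to $\theta_i$ at the chosen places, and are unramified elsewhere.

Single out one place $w$ above $v_1$. Let $I$ be an Iwahori subgroup at $w$, and let $\chi$ run over the $m!$ characters of $I$ attached to $\theta_1$. Let $K^w$ be the maximal compact subgroup away from $w$, and $\sigma$ the tensor product of the remaining types. Since our types have no self-twists, $\sigma$ is irreducible on $K^w\cap\bU^{\rm der}$. Realize $\sigma$ on a lattice $\Lambda$ over a cyclotomic ring $\mathcal O$, with an invariant totally positive Hermitian form. Let $M_\chi$ be the module of $K^wI$-equivariant functions $\bU(F)\backslash\bU(\A_F^\infty)\to\Lambda\otimes\chi$. By $(*)$, the only torsion elements of $\bU(F)$ are $\pm1$. So $M_\chi$ is an orthogonal sum of copies of $\Lambda$, one for each double coset.

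Let $\mathbb T$ be the $\mathcal O$-algebra generated by the Hecke operators at unramified split places on $\bigoplus M_\chi$. The property of transferring is preserved by Galois conjugation of eigenvalues and, by Step 3, by congruences. It therefore cuts out an open and closed subset of $\operatorname{Spec}\mathbb T$, with idempotent $\mathbf e\ne0$. This idempotent is self-adjoint, as Hecke operators are normal. We must show that $\mathbf e=1$.

Regard $M_\chi$ as a positive definite $\Z$-lattice. It is generated by the vectors $f$ that are not sums of two nonzero orthogonal vectors. Such an $f$ is supported on one double coset, and $\mathbf ef\in\{0,f\}$. Hence $\mathbf e$ acts pointwise:
\[
(\mathbf ef)(g)=\mathbf e_\chi(g)f(g),\qquad \mathbf e_\chi(g)\in\operatorname{End}\Lambda .
\]
Let $s$ be a simple affine reflection at $w$, with root group $x_s$. Then $\mathbf e$ commutes with the map $M_\chi\to M_{s\chi}$ sending $f$ to $g\mapsto\sum_{a\in\F_{p_1}}f(gx_s(a)\dot s)$. The points $gx_s(a)\dot s$ lie in distinct double cosets, again by $(*)$. Therefore $\mathbf e_{s\chi}(g)=\mathbf e_\chi(gx_s(a)\dot s)$ for every $a$.

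Each panel of the building lies in at least three chambers, so $\mathbf e_\chi$ takes equal values on adjacent chambers. It is thus right invariant under $\SL_m(F_w)$, and by strong approximation under $\bU^{\rm der}(\A_F^\infty)$. By Schur's lemma it is scalar, say $\mathbf e_\chi=\sum_\eta c_\eta\eta$ for automorphic characters $\eta$ of $\bU$.

Take an eigenform $f$ with $\mathbf ef=f$. Its Galois representation has a Steinberg place, so it has no self-twist. The forms $\eta f$ are therefore linearly independent, and $f=\sum c_\eta\eta f$ gives $\mathbf e_\chi=1$.
\end{proof}

\subsection{A converse theorem}

Keep the assumptions on $E/F$, and suppose $m=2n+1$ with $n$ even. Let $\Pi$ be an irreducible admissible representation of $\GL_n(\A_E)$, tempered everywhere, whose central character is trivial on $E^\times$. Let $\psi$ be a nontrivial character of $\A_F/F$, extended to $\A_E$ by the trace. Let $T$ be a finite set of finite places of $F$, all split in $E$. It is to contain the places below $v_0,v_1$, those above $2$, those where $\psi$ or $\Pi$ ramifies, and one further place $v$.

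\begin{proposition}\label{prop:conv}
Suppose that for every RACSDC $\tau$ on $\GL_m(\A_E)$, unramified outside $T$ and of type $\theta_i$ at $v_i$ for $i=0,1$, the completed function $L(s,\tau\times\Pi)$ is entire, bounded in vertical strips, and satisfies the usual functional equation. Then $\Pi$ agrees at almost all places with an isobaric sum of cuspidal automorphic representations.
\end{proposition}

Let $N_n\subset\GL_n$ be the upper unipotent group. For a Whittaker function $W$ of $\Pi$ and a nonzero row vector $x\in E^n$, put
\[
U_x(W)=\sum_{\substack{\delta\in N_n(E)\backslash\GL_n(E)\\ e_n\delta=x}}W(\delta),\qquad e_n=(0,\dots,0,1).
\]
For cuspidal automorphic $\Pi$ this does not depend on $x$. We will show that, after smoothing, it is a continuous function of $x$, and then average over $x$.

\begin{proof}
Write $\A=\A_F$, let $\varpi$ be a uniformizer at $v$, and let $q$ be the size of the residue field. We write $\|\cdot\|$ for adelic norms and heights. The letter $C$ denotes constants depending only on $E$, $n$ and $\Pi$.

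For $W$ in a bounded set of Whittaker functions of fixed level,
\begin{equation}\label{eq:gauge}
U_x(|\Pi(b)W|)\ll\|x\|^C\|b\|^C\qquad(b\in\GL_n(\A_E)).
\end{equation}
Indeed, $W$ is majorized by a gauge \cite[\S\S2, 8, 12]{JPSS}. Summing over the rational torus gives $\ll\prod_i|\alpha_i|^{-Ri^2}$ for any large $R$, where the $\alpha_i$ are the simple roots. The remaining sum is an absolutely convergent Eisenstein series on $\GL_{n-1}$, which has moderate growth.

\step{Step 1: the zeta integral.} Let $\bG$ be the unitary group of $Y\oplus Ee\oplus Y^*$, where $Y=E^n$ and $Y^*$ are isotropic, dual to each other, and orthogonal to $e$. Let $\bH$ be the stabilizer of $e$. Let $\bP=\GL(Y)\bN$ be the stabilizer of the affine space $e+Y$, and put $\bZ=\bN\cap\bH$. The map $\sn\mapsto\sn e-e$ identifies $\bN/\bZ$ with $Y$. Put $\psi_x(\sn)=\psi(x(\sn e-e))$. Fix a standard maximal compact subgroup $K$ of $\bG(\A)$.

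A \emph{section} is a smooth function $f_s$ on $\bH$, valued in the Whittaker model of $\Pi$, such that
\[
f_s(bzh)=|\det b|^{s+(n-1)/2}\,\Pi(b)f_s(h)\qquad(b\in\GL(Y),\ z\in\bZ).
\]
For a Whittaker function $W$ on $\bG$ put $\Psi(W,f_s)=\int_{N_n\bZ\backslash\bH}W(h)f_s(h)(1)\,dh$. We use the following local facts \cite{BS,CW}.
\begin{itemize}
\item For unramified data, $\Psi=L(s,\tau\times\Pi)/L(2s,\Pi,\mathrm{As})$.
\item For tempered data, $\Psi$ converges absolutely when $\re s>0$, by the usual estimates for Whittaker functions. It can be made nonzero at any given point.
\item At a split finite place, let $\tilde f_{1-s}$ be the image of $f_s$ under the normalized intertwining operator. It is a section for $\Pi^{c\vee}$, and $\Psi(W,\tilde f_{1-s})=\gamma(s,\tau\times\Pi,\psi)\Psi(W,f_s)$ up to a constant. As $n$ is even, the constant does not depend on $\tau$ \cite[Theorems 1.1, 1.2 and \S2.2]{CW}.
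\end{itemize}

Fix $\sigma$ large in terms of the constants $C$. Then fix a generic discrete series representation $\tau_\infty$ of $\bG(F_\infty)$ so regular that its smooth matrix coefficients are $O(\|g\|^{-A})$, with $A$ large in terms of $\sigma$. The implied constant is a product of continuous seminorms of the two vectors (\cite{TV}, \cite[\S15.2]{Wa}). Fix a generic real $s_0$ slightly less than $\sigma/2$. Fix a smooth vector $y$, with Whittaker function $W_y$, and flat archimedean sections for $\Pi$ and $\Pi^{c\vee}$, such that the two integrals $\Psi_\infty(s),\widetilde\Psi_\infty(s)$ against $W_y$ are nonzero at $s_0$. These two sections need not be related.

A \emph{test function} is a product $\phi=\bigotimes_{w\ne v}\phi_w$ of the following kind.
\begin{itemize}
\item $\phi_\infty(g)=\langle\tau_\infty(g)y,y'\rangle$ for a smooth vector $y'$.
\item At finite places $\phi_w\in C_c^\infty$. It is right $K_w$-invariant outside $T$, and is $1_{K_w}$ almost everywhere.
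\item At $v_0,v_1$ it lies in the Bernstein component of the given type, for right translation.
\end{itemize}
This class is stable under left translation. Let $W_{\phi_w}$ be the integral of $\phi_w$ on the left against the generic character of $N_n\bN$.

Outside $T\cup\infty$ take the spherical sections. At the places of $T-\{v\}$ choose sections so that some test function satisfies
\begin{equation}\label{eq:nonzero}
\Psi(W_{\phi_w},f_{s_0})\ne0\quad\text{for all }w\ne v.
\end{equation}
This is possible. At infinity $W_{\phi_\infty}$ is a multiple of $W_y$, nonzero for some $y'$ by Schur orthogonality. At a finite place the restrictions of the $W_{\phi_w}$ to $\bP$ form a nonzero $\bP$-module. By the Gelfand--Kazhdan theorem they include all Whittaker functions on $\GL(Y)$ with compact support modulo $N_n$, so a section of small support works.

At $v$, take $\tilde f_{1-s}$ supported where $h^{-1}Y$ lies in a compact set of subspaces transverse to $Y$. Let $f_s$ be its preimage under the intertwining operator. Then $f_s(1)$ is a rational function of $q^{-s}$ times the integral of $\tilde f_{1-s}$ over the open cell. So we can arrange that $f_{s_0}(1)$ is the spherical Whittaker function $W_v^\circ$. After clearing denominators, both $f_s$ and $\tilde f_{1-s}$ are polynomial sections at each place of $T$.

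Put $\hat\phi(x,h)=\int_{\bN(\A^v)}\phi(\sn h)\bar\psi_x(\sn)\,d\sn$, and
\[
\xi(x)=\Big(\int_{\bZ\backslash\bH(\A^v)}\hat\phi(x,h)f_{s_0}(h)\,dh\Big)\otimes W_v^\circ,\qquad B(x)=U_x(\xi(x)).
\]
Define a distribution $\mu$ on $Y_0=\mathcal O_{E_v}^n$ by
\[
\mu(\beta)=\sum_{x\in E^n-0}B(x)\int_{Y_0}\beta(u)\bar\psi_v(xu)\,du .
\]
A \emph{ball of level $j$} is a coset of $\varpi^jY_0$ in $Y_0$. Let $R_j$ be the set of $u\in E^n\cap Y_0$ with $\|u\|\le q^{\delta j}$. Here $\delta>0$ is fixed so small that, by the product formula, distinct points of $R_{j+1}$ lie in distinct balls of level $j$ for large $j$. The main estimate is
\begin{equation}\label{eq:key}
\mu(\mathcal B)\ll q^{-(2n+2)j}\quad\text{for every ball $\mathcal B$ of level $j$ that misses }R_j .
\end{equation}
We prove it in Steps 2 and 3. There the implied constants depend on $y'$ only through a continuous seminorm.

\step{Step 2: the geometric expansion.} Let $u_0\in\mathcal B$, and choose $\sn_0\in\bN(\mathcal O_v)$ with $\sn_0e=e+u_0$. Let $K'\subset K_v$ be the principal congruence subgroup of level $\varpi^{2j}$. Extend $\phi$ to $\bG(\A)$ by
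\[
\phi_v=\operatorname{vol}(K'\cap\bH)^{-1}1_{\sn_0K'},
\]
and put $\varphi(g)=\sum_{\gamma\in\bG(F)}\phi(\gamma g)$.

Let $i=\lfloor\eta j\rfloor$, where $\eta>0$ is small in terms of $\delta$ and $C$. At $v$, translate both $f_s$ and $\tilde f_{1-s}$ on the right by $\varpi^{-i}\in\GL(Y)$. Multiply both by the exponential in $s$ that restores the value $f_s(1)$. For $\kappa\in K_v\cap\bH$, the new $f_s(\kappa)$ is $\lambda\Pi(b)$ applied to a value of the old section on $K_v$, where $\|b\|\le q^{Ci}$. The action of $\varpi^i$ on Pl\"ucker coordinates gives
\begin{equation}\label{eq:lambda}
|\lambda|\le\min\big(1,\,q^{-2i}/\dist_v(\kappa^{-1}Y,Y)\big)^{\re s}\qquad(\re s>0).
\end{equation}
For $\tilde f_{1-s}$ with $\re(1-s)=\sigma$, the same description holds with $|\lambda|\le q^{C\sigma i}$. On its support, the pairing between $\kappa^{-1}Y$ and $Y$ has determinant $\gg q^{-Ci}$ at both places above $v$.

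Let $J(s)=\Psi(W_\varphi,f_s)$ and $\widetilde J(1-s)=\Psi(W_\varphi,\tilde f_{1-s})$ be the global integrals. Fold the integration over $N_n(E)\backslash N_n(\A_E)$ into the integral over $\bH$, and group the terms of $\varphi$ by cosets of $\bP(F)$. This gives $J(s)=\sum_{\gamma\in\bG(F)/\bP(F)}J_\gamma(s)$, where
\[
J_\gamma(s)=\sum_{x\ne0}\int_{\bZ\backslash\bH(\A)}\Big(\int_{\bN(\A)}\phi(\gamma\sn h)\bar\psi_x(\sn)\,d\sn\Big)U_x(f_s(h))\,dh .
\]
The same holds for $\widetilde J$. For large $j$ the section at $v$ is invariant under $K'\cap\bH$, so
\[
J_1(s_0)=\mu(u_0+\varpi^{2j}Y_0).
\]

Let $\hgt\gamma$ be the height of the subspace $\gamma Y$. We claim that for $1\le\re s\le\sigma$,
\begin{equation}\label{eq:term}
J_\gamma(s)\ll q^{Cj}(\hgt\gamma)^{C-\re s}\sup|\lambda| ,
\end{equation}
and likewise for $\widetilde J_\gamma$. The supremum is over the $\kappa$ in the support of the section for which $\gamma\bP(F_v)\kappa$ meets $\sn_0K'$.

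By reduction theory we can represent the coset by $\gamma=\kappa'\sn'ta$, with $\kappa'\in K$, $\sn'\in\bN(\A)$, $t\in U(Ee)(\A)$ and $a\in\GL_n(\A_E)$, where $|\det a|=\hgt\gamma$ and $\|a\|\ll(\hgt\gamma)^C$. Substitute $h=a^{-1}b\kappa$ and conjugate $\sn$ by $ta$. This produces a factor $(\hgt\gamma)^{O(1)-\re s}$ and replaces $x$ in the character by $x'=xa^{-1}t$.

The support of $\phi$ confines $t$ and the finite parts of $b,\sn$ to fixed compact sets. Its left invariance confines the finite part of $\varpi^{2j}x'$ to a fixed compact set. At infinity, integration by parts bounds the inner integral by $(1+|x'_\infty|)^{-R}\|b\|^{-A/C}$ for any $R$. Now \eqref{eq:gauge} gives \eqref{eq:term}. As $t$ is confined to a compact set, only $O(R^C)$ cosets of height at most $R$ contribute. This also justifies the rearrangement for $C\le\re s\le\sigma$.

If $\gamma$ contributes, there is $g_0\in\sn_0K'$ with
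\begin{equation}\label{eq:incidence}
\gamma Y=g_0\kappa^{-1}Y,\qquad g_0e\in\gamma(e+Y),\qquad g_0e\equiv e+u_0\pmod{\varpi^{2j}} .
\end{equation}

Consider $J$. If $\gamma Y=Y$, then $\gamma$ lies in a fixed finite subset of $U(Ee)(F)$, and \eqref{eq:incidence} forces $\gamma=1$ for large $j$. Otherwise $\dist_v(\gamma Y,Y)\gg(\hgt\gamma)^{-C}$. So either $\hgt\gamma\gg q^{i/C}$ or $\dist_v(\kappa^{-1}Y,Y)\ge q^{-i}$. By \eqref{eq:lambda} and \eqref{eq:term},
\begin{equation}\label{eq:right}
J(s)\ll q^{Cj}\quad(\re s=\sigma),\qquad J(s_0)-J_1(s_0)\ll q^{Cj-\sigma i/C}.
\end{equation}

Consider $\widetilde J$. Since $\sn_0$ fixes $Y$ pointwise and $\eta$ is small, \eqref{eq:incidence} and the support of $\tilde f$ show that $\gamma Y$ pairs perfectly with $Y$. So there is a unique $u_\gamma\in Y$ with $e+u_\gamma\perp\gamma Y$. We also have $g_0e\perp\gamma Y$. Cramer's rule now gives
\[
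\|u_\gamma\|\ll(\hgt\gamma)^C,\qquad |u_\gamma-u_0|_v\ll q^{-2j}(\hgt\gamma)^C .
\]
As $\mathcal B$ misses $R_j$, we get $\hgt\gamma\gg q^{\delta j/C}$. Hence, for $\re(1-s)=\sigma$,
\begin{equation}\label{eq:left}
\widetilde J(1-s)\ll q^{Cj+C\sigma i-\sigma\delta j/C}\le q^{Cj-\sigma\delta j/(2C)} .
\end{equation}

\step{Step 3: the spectral expansion.} The function $\varphi$ is cuspidal because of the condition at $v_0$. It is a finite sum of forms in cuspidal representations with archimedean component $\tau_\infty$, each having archimedean vector $y$. These representations have base changes $\tau$, compatible at split and unramified places \cite[Corollaire 5.3]{La}. Each $\tau$ is supercuspidal at $v_0$, so it is RACSDC and our hypothesis applies to it. All the $\tau$ have the same archimedean factor $L_\infty(s)$. Thus
\[
J(s)=\frac{\Psi_\infty(s)\,\Theta(s)}{L_\infty(s)L^T(2s,\Pi,\mathrm{As})},\qquad
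\Theta(s)=\sum_\tau\Psi_T(W_\tau,f_s)\,L_\infty(s)L^T(s,\tau\times\Pi),
\]
and similarly for $\widetilde J$.

The local and global functional equations give $\Theta(s)=c_1c_2^{\,s}\widetilde\Theta(1-s)$ with fixed $c_1,c_2$. The left side is holomorphic for $\re s>0$ and the right side for $\re s<1$. So $\Theta$ is entire and bounded in vertical strips. Hence $\log|\Theta(s_0)|$ is at most the integral of $\log|\Theta|$ against harmonic measure on the boundary of the strip $1-\sigma\le\re s\le\sigma$. The left edge has mass at least $1/4$.

The functions $\Psi_\infty,\widetilde\Psi_\infty$ are nonzero, holomorphic and bounded on every strip $\sigma\le\re s\le R$. Jensen's inequality on such a strip, with $R$ large, shows that their logarithms are integrable against our harmonic measure. Dividing by them therefore costs only a constant. From \eqref{eq:right} and \eqref{eq:left} we get $J(s_0)\ll q^{Cj-\sigma\delta j/C}$. For $\sigma$ large it follows that
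\[
\mu(u_0+\varpi^{2j}Y_0)\ll q^{-(4n+2)j}.
\]
Summing over the $q^{2nj}$ such balls in $\mathcal B$ proves \eqref{eq:key}. For bounded $j$ it follows directly from \eqref{eq:gauge}.

\step{Step 4: $B$ is continuous.} Let $j$ be large and $u\in R_{j+1}$. Inside $u+\varpi^jY_0$, every ball of level $j+1$ other than $u+\varpi^{j+1}Y_0$ misses $R_{j+1}$. So by \eqref{eq:key} the limit $c_u=\lim_r\mu(u+\varpi^rY_0)$ exists, and
\[
c_u=\mu(u+\varpi^jY_0)+O(q^{-(2n+2)j}).
\]
If $u\notin R_j$, the ball $u+\varpi^jY_0$ misses $R_j$, so $c_u\ll q^{-(2n+2)j}$. There are only $q^{2nj}$ balls of level $j$. Hence $\sum|c_u|<\infty$ and $\mu=\sum_{u\in E^n\cap Y_0}c_u\delta_u$.

By Fourier inversion and the product formula, for $x\in E^n$ we have
\[
\sum_{x'\equiv x\bmod\mathcal O_{E_v}}B(x')=\sum_uc_u\,\bar\psi^v(xu).
\]
The right side is continuous on $(\A_E^v)^n$. Convolving $\phi_\infty$ on the left with a Schwartz function on $\bN(F_\infty)$ gives another test function. In this way we can multiply $\xi(x)$ by any function in $C_c^\infty(E_\infty^n)$. If its support is small enough, the left side is just $B(x)$ near the support of $\xi$. A partition of unity now shows that, whenever $\xi$ has compact support, $B$ extends to a continuous compactly supported function on $(\A_E^v)^n$.

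\step{Step 5: averaging.} Suppose $\xi$ has compact support. For $g\in\GL_n(\A_E^v)$ put $B_g(x)=U_x(\Pi(g)\xi(xg))$. Up to a fixed power of $|\det g|$, this is the function $B$ for the test function $\phi(g^{-1}\,\cdot)$. So it extends continuously, and we may define
\[
\Phi(g)=|\det g|\int_{(\A_E^v)^n}B_g(x)\,dx .
\]
The numbers $\mu(\varpi^rY_0)$ are Riemann sums for $\int B$, up to a fixed constant. So the integral is a multiple of the atom $c_0$. Our bounds, which are uniform in $y'$, show that $\Phi$ is continuous and of moderate growth in $g_\infty$. It is right invariant under a compact open subgroup. For $\gamma\in\GL_n(E)\cap\GL_n(\mathcal O_{E_v})$ we have $B_{\gamma g}(x)=B_g(x\gamma)$. Thus $\Phi$ defines a function on $\GL_n(E)\backslash\GL_n(\A_E)/\GL_n(\mathcal O_{E_v})$.

Let $S$ consist of $T-\{v\}$ and the infinite places. By strong approximation, choose $\alpha_r\in E^\times$ tending to $1$ in $E_S$ and to $0$ in $\A_E^{S,v}$. The central character gives $U_{\alpha_rx}=U_x$. Letting $r\to\infty$ in $B_g(\alpha_rx)$, we find that for every nonzero $x\in E^n$,
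\[
B_g(x_S,0)=U_x\big(\Pi(g)(\xi_S(xg_S)\otimes W^{\circ,S})\big).
\]
It follows that $B_g(x)$ is $B_g(x_S,0)$ times the indicator that $xg$ is integral outside $S\cup\{v\}$. So $\Phi(g)$ is a constant times $|\det g_S|\int B_g(x_S,0)\,dx_S$. By the last display and the density of $E^n$ in $E_S^n$, the function $\Phi$ has the Hecke eigenvalues of $\Pi$ outside $T$.

We can arrange that $\Phi\ne0$. The Whittaker coefficient of $g\mapsto U_{e_n}(\Pi(g)W)$ is $W$ \cite[\S6]{CPS}, and $\xi(e_n)(1)\ne0$ for the test function in \eqref{eq:nonzero}. So $B_g(e_n)\ne0$ for some $g\in N_n(E_\infty)$. Now cut $\xi_S$ off to a small neighbourhood of $e_n$ by left convolution along $\bN$.

\step{Step 6: cuspidal support.} Smooth $\Phi$ on the right at infinity, and take a minimal standard parabolic along which its constant term is nonzero. This constant term is cuspidal on the Levi subgroup $\prod_{i\le r}\GL_{n_i}$. It therefore pairs nontrivially with some cuspidal eigenform, giving a nonzero continuous function $h$ of $(|\det_i|)_i\in\R_{>0}^r$.

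At a place $w$ outside $T$, the Hecke algebra of the Levi subgroup is finite over that of $\GL_n$. So the translates of $h$ by $(q_w^{\Z})^r$ span a finite dimensional space. Using two places of different residue characteristic, the same holds for a dense subgroup of $\R_{>0}^r$, and hence for the whole group. This span contains a character, which satisfies the same Hecke relations as $h$. Twisting the cuspidal representation by it gives the required isobaric sum.
\end{proof}

\subsection{Descent}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Let $F'$ be the given field. By Brauer's theorem, $1=\sum a_i\Ind_{F_i}^\Q\chi_i$, where $F'/F_i$ is solvable and $\chi_i$ is a character of its Galois group. Choose a prime $m=2n+1$ with $n$ even and $n\ge D[F':\Q]$.

Let $L/\Q$ be a finite Galois extension containing $F'$ over which the image of $r$ has connected Zariski closure. Let $a$ be a product of two distinct odd primes unramified in $L$. Then $F'(\sqrt{-a})$ satisfies $(*)$, because $F'(\zeta_j)$ has even degree over $F'$ and does not contain $\sqrt{-a}$. By \cite[Lemma 4.1.2]{CHT} there is a totally real solvable Galois field $F\ne\Q$ such that $E=F(\sqrt{-a})$ has the following properties.
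\begin{itemize}
\item $E/F$ is unramified at all finite places. It is split above $2\ell$ and above the primes where $r$ or $F'$ ramifies.
\item $E$ is linearly disjoint from $L$.
\item $\widetilde E=EF'$ satisfies $(*)$. As noted above, this only requires finitely many primes to split.
\end{itemize}
By (L1), $r|_{G_{EF_i}}$ is automorphic. Let $\pi_i$ be the corresponding unitary cuspidal representation.

Define $\Pi_i$ on $\GL_n(\A_E)$ place by place, by inducing the parameters of $\pi_i\otimes\chi_i$ from $EF_i$ to $E$ and adding trivial characters. It is tempered, has automorphic central character, and ramifies only at split places. Every ideal class of $F$ contains a prime split in $E$, so $\psi$ can also be chosen to ramify only at split places. Choose $\mathcal K$ away from all this ramification, and $T$ containing no place above $\mathcal K$ except those below $v_0,v_1$.

Then each $\tau$ in Proposition \ref{prop:conv} is marked. By Proposition \ref{prop:bc} and (L1), it has a cuspidal base change to $EF_i$, compatible at every place. Hence
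\[
L(s,\tau\times\Pi_i)=L(s,\tau_{EF_i}\times(\pi_i\otimes\chi_i))\,L(s,\tau)^{\,n-D[F_i:\Q]},
\]
with the same identity for global $\epsilon$-factors. As $m>D$, the right side is entire, is bounded in vertical strips \cite{GS}, and has the functional equation. So Proposition \ref{prop:conv} applies to each $\Pi_i$.

It follows that at almost all places the unitary normalization of $r|_{G_E}$ agrees with a sum $\sum b_j\sigma_j$, where $b_j\in\Z$ and the $\sigma_j$ are distinct unitary cuspidal representations. By Rankin--Selberg theory, $\sum b_j^2$ is the order of the pole at $s=1$ of
\[
L^S(s,(r\otimes r^\vee)|_{G_E})=\prod_iL^S(s,(\pi_i\otimes\chi_i)\times\pi_i^\vee)^{a_i},
\]
for a large finite set $S$. Since $r$ is irreducible over $\widetilde E$, this order is $\sum_{\chi_i=1}a_i=1$. So $r|_{G_E}$ matches a single cuspidal representation $\sigma$. By strong multiplicity one, $\sigma$ is $\operatorname{Gal}(E/\Q)$-invariant and essentially self-dual.

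It remains to identify $\sigma_\infty$. Compare the functional equations of $L(s,\sigma)$ and $\prod L(s,\pi_i\otimes\chi_i)^{a_i}$. All their local factors have divisors in $\re s<1/2$, so the two products of factors over $S\supseteq\infty$ have equal divisors. The archimedean contributions lie in a horizontal strip. The others are finite combinations of vertical arithmetic progressions, and such a combination vanishes if it lies in a horizontal strip. So the archimedean factors agree.

Write the parameter of $\sigma$ at an infinite place as $\bigoplus(z/\bar z)^{k_j}(z\bar z)^{s_j}$, with $k_j\in\frac12\Z$ and $|\re s_j|<1/2$. It is the same at all infinite places and is stable under conjugation. Let $h_j$ be the Hodge--Tate weights of $r$, shifted to be symmetric about $0$. We have shown that $\{s_j+|k_j|\}=\{|h_j|\}$. Hence $s_j=0$ and $\{k_j\}=\{h_j\}$. So a twist of $\sigma$ is regular algebraic and polarized, and $r|_{G_E}$ is automorphic. As $E/\Q$ is solvable, (L1) finishes the proof.
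\end{proof}

\subsection{Lifting orthogonal representations}

\begin{proposition}\label{prop:orth}
Let $D\ge2$ and $\ell>2(D+1)$. There are at most $(\ell X)^{O_D(1)}$ orthogonal representations $V:G_\Q\to\GL_D(\overline\F_\ell)$ with $N(V)\le X$ that are irreducible on the commutator subgroup of $G_\Q$.
\end{proposition}

\begin{proof}
Fix $N=N(V)$ and put $E=\Q(\sqrt{1-8\ell N})$, in which all primes dividing $\ell N$ split. If $c$ is complex conjugation, the pairing $(x,cy)$ on $V$ is symmetric. So $V|_{G_E}$ is polarized and totally odd, with multiplier the quadratic character of $E$. It is irreducible over $E(\zeta_\ell)$.

At each $p\mid N$, the representation $V$ has a local lift \cite[\S2.4.4]{CHT}. At $\ell$ it has a potentially diagonalizable crystalline lift with distinct weights in $[0,D\ell]$ \cite[Theorem 6.4.4]{EG}. By \cite[Theorem 4.3.1]{BLGGT}, $V|_{G_E}$ has a polarized lift $r_0$, unramified outside $\ell N$ and connected to these local lifts. By \cite[Theorem 4.5.1]{BLGGT}, $r_0$ is automorphic and irreducible over $EF'$ for some totally real Galois field $F'$.

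Fix an everywhere unramified algebraic Hecke character $\lambda$ of $E$ with weights $0$ and $24D\ell$, and put $r=\Ind_E^\Q(r_0\otimes\lambda)$. This representation is self-dual up to twist and has distinct Hodge--Tate weights. Over $F'$ it is irreducible, and it is automorphic by quadratic automorphic induction. By Theorem \ref{thm:descent} it comes from a cuspidal representation $\pi$ of $\GL_{2D}(\A_\Q)$, which we normalize to have central character of finite order.

Lifting does not change Swan conductors, and $r$ is crystalline at $\ell$ with weights $O(D\ell)$. So $\pi$ has analytic conductor at most $(\ell N)^{O_D(1)}$. By \cite[Theorem A.1]{BTZ}, there are $O_D(Q^{4D+1})$ normalized cuspidal representations of analytic conductor at most $Q$. Finally, $\pi$ determines $\bar r|_{G_E}=V\otimes(\bar\lambda\oplus\bar\lambda^c)$, which leaves at most four choices for $V$. Now sum over $N\le X$.
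\end{proof}

\subsection{The multiplicity bound}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The semisimplification of $\Ind_k^\Q\bar\rho$ has conductor at most $D_k^dX$, and determines $\bar\rho$ up to boundedly many choices. So we may assume $k=\Q$. Fix $N=N(\bar\rho)$. We say that there are \emph{few} objects if there are at most $(\ell N)^{O_d(1)}$.

Let $\Gamma$ be the image of $\bar\rho$. It has no nontrivial normal $\ell$-subgroup. By Larsen--Pink \cite[Theorem 0.2]{LP}, it has normal subgroups $\Gamma_2\le\Gamma_1$ such that $[\Gamma:\Gamma_1]\le J(d)$, the group $\Gamma_2$ is abelian, and $\Gamma_1/\Gamma_2=\prod T_i$ with $T_i$ simple of Lie type over $\F_{\ell^{a_i}}$. The $T_i$ are generated by $\ell$-elements and $\ell>d$, so $\Gamma_1$ preserves each isotypic component of $\Gamma_2$. Each constituent of $\bar\rho|_{\Gamma_1}$ is therefore a projective representation of $\prod T_i$, and each $T_i$ acts nontrivially in one of them. So the number and the ranks of the $T_i$ are $O_d(1)$.

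The fixed field $k_1$ of $\Gamma_1$ has bounded degree and is unramified outside $\ell N$. Its discriminant is thus at most $(\ell N)^{O_d(1)}$, and there are few choices for it \cite{Sc}.

Suppose there is at least one factor $T_i$. Choose one factor $T$ in each $\Gamma$-orbit, and let $W$ be the Lie algebra of the corresponding adjoint algebraic group. For large $\ell$, it is an irreducible $T$-module with restricted highest weight and nondegenerate Killing form. Let $\Gamma_W\ge\Gamma_1$ be the stabilizer of its isomorphism class.

Every automorphism of $T$ is an algebraic automorphism composed with a field automorphism. By Steinberg's theorems \cite{St}, it preserves the class of $W$ only if it is algebraic. The algebraic automorphism is then unique, by Schur's lemma. So $W$ extends to an orthogonal representation of $\Gamma_W$.

Let $V$ be the tensor product, over the orbits, of the tensor inductions of these $W$ to $\Gamma$. It is orthogonal, of dimension $O_d(1)$. Its restriction to $\Gamma_1$ is a tensor product of distinct Frobenius twists of adjoint modules, involving every $T_i$. By Steinberg's tensor product theorem, this is a faithful irreducible representation of the perfect group $\prod T_i$. The ramification breaks of $V$ are at most the largest break of $\bar\rho$, so $N(V)\le N^{\dim V}$. By Proposition \ref{prop:orth} there are few $V$. Hence there are few quotients $G_{k_1}\to\prod T_i$.

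The Frobenius twists of $V$ are counted by the same proposition. At least $a_i/J(d)$ of them are distinct, because $V|_{T_i}$ involves a nonempty set of at most $J(d)$ twists modulo $a_i$. So $a_i\le(\ell N)^{O_d(1)}$. An irreducible projective representation of $T_i$ of degree at most $d$ is a tensor product of at most $d$ twists of restricted modules. There are $(\ell a_i)^{O_d(1)}$ of these. So there are few choices for the projectivization of each constituent of $\bar\rho|_{G_{k_1}}$.

Two possible constituents with the same projectivization differ by a character of $G_{k_1}$. This character is tame above $\ell$ and has conductor dividing $(\ell N)^{O_d(1)}$. By class field theory and Minkowski's bound there are few such characters. Finally, every constituent of $\bar\rho$ occurs in $\Ind_{k_1}^\Q(\bar\rho|_{G_{k_1}})$, which has bounded dimension. So there are few $\bar\rho$, and we sum over $N\le X$.
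\end{proof}

\subsection{The discriminant bound}

\begin{proof}[Proof of Corollary \ref{cor:malle}]
Compose a surjection $G_k\to G$ with the given representation. Each isomorphism class of representations arises from $O_G(1)$ surjections. A prime not dividing $|G|$ has conductor exponent at most $d$, and the other primes contribute $O_{k,G}(1)$. So the conductor is $\ll(N\mathfrak n)^d$, and Theorem \ref{thm:main} gives (i).

A tamely ramified prime divides the discriminant to order at least $a(G)$. So every member of $\mathcal F_{\disc,k}(G;X)$ has conductor $\ll X^{d/a(G)}$, which gives (ii). For a simple group of Lie type, use its adjoint representation, whose dimension is bounded in terms of the rank.
\end{proof}

\end{document}
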